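# Newton's convex body of least resistance is developable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every solution of Newton's problem of minimal resistance among convex bodies is $C^1$ and developable outside a closed set of measure zero. No regularity or symmetry is assumed, and the convex base and the height are arbitrary.

## 1. The problem and the result

Let $\Omega\subset\mathbb R^2$ be bounded, open and convex, let $M>0$, and let $\mathcal C$ be the class of convex functions $u:\Omega\to[0,M]$. Newton's problem is to minimize over $\mathcal C$ the resistance
$$F(u)=\int_\Omega f(\nabla u)\,dx,\qquad f(p)=\frac1{1+|p|^2}.$$
The body is the region under the graph of $M-u$. Its convexity guarantees the single impact condition.

When only the single impact condition is imposed, the infimum is known, both for hollows (Plakhov 2014; Akopyan–Plakhov, the source paper) and for bodies (Plakhov 2016). The convex problem, posed by Buttazzo and Kawohl in 1993, remains the central open problem of the subject.

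Computations (Lachand-Robert–Oudet 2005; Wachsmuth 2014) suggest that the optimal surface consists of flat and developable pieces meeting along ridges. The analytic candidates (Lachand-Robert–Peletier 2001; Lokutsievskiy–Zelikin 2020) assume such a structure. The best rigorous results I know, quoted from memory, are these.

* Minimizers exist, and satisfy $|\nabla u|\notin(0,1)$ a.e. (Buttazzo–Ferone–Kawohl, *Math. Nachr.* 173, 1995).
* On a disc they are not radial, and $\det D^2u=0$ on open sets where $u$ is $C^2$ (Brock–Ferone–Kawohl, *Calc. Var.* 4, 1996).
* They are not strictly convex on any open set (Lachand-Robert–Peletier, *Ann. IHP C* 18, 2001).
* They are developable on open sets where they are $C^1$, and extreme points lie in the closure of the singular points (Plakhov, *Nonlinearity* 34, 2021; *Calc. Var.* 61, 2022).
* Certain conical parts are impossible (Lokutsievskiy–Wachsmuth–Zelikin, *Calc. Var.* 61, 2022).

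The developability results are conditional, because the singular points of a convex function can be dense. To my knowledge, the lateral surface was not known to contain any open $C^1$ piece, and its extreme points were not known to have zero area.

A **ruling** is a nondegenerate segment on which $u$ is affine. Interior points of segments always mean relative interior points.

**Theorem 1.** *Let $u$ be any minimizer of Newton's problem. There is an open set $\mathcal R\subset\Omega$ with $|\Omega\setminus\mathcal R|=0$ such that:*

1. *$u\in C^1(\mathcal R)$.*
2. *Every $x\in\mathcal R$ is an interior point of a ruling. The tangent plane is constant along the interior of this ruling.*
3. *If $p=\nabla u(x)\ne0$, the ruling can be chosen with unit normal $\nu$ satisfying $4(p\cdot\nu)^2>1+|p|^2$. In particular it makes an angle greater than $30^\circ$ with $\nabla u(x)$.*

Thus all singular and extreme points of the graph lie over a closed, nowhere dense null set. Moreover, $\nabla u(\mathcal R)$ consists of nondifferentiability points of the conjugate $u^*$, so it is covered by countably many Lipschitz curves. The surface area measure of the graph is therefore carried by countably many rectifiable curves on the sphere.

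The theorem determines the local structure of the optimal body almost everywhere. It does not give a formula for that body. It follows from a general result.

**Theorem 2.** *Let $f\in C^3(\mathbb R^2)$ be bounded, put $H=D^2f$, and let $u$ minimize $F$ over $\mathcal C$. Almost every point of*
$$\Omega_*=\{x:\ \nabla u(x)\text{ exists},\ \nabla u(x)\ne0,\ \det H(\nabla u(x))\ne0\}$$
*has a neighbourhood in which $u$ is $C^1$ and every point $y$ is interior to a ruling whose normal satisfies $H(\nabla u(y))\nu\cdot\nu>0$.*

The proof has three steps. First, one ruling with this sign forces a whole rhombus of such rulings. Second, if the theorem failed, a suitable affine blow-up would avoid these rhombi and would be a supersolution of the limiting Euler equation. Third, such a blow-up is unstable.

I use ideas from Rochet and Choné's sweeping conditions, Plakhov's nose stretching, and the Legendre transform approach of Lokutsievskiy and Zelikin. Section 6 adapts the Macbeath-region coverings of Ewald–Larman–Rogers and Bárány–Larman.

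## 2. Tools from convex analysis

From now on $f$ and $u$ are as in Theorem 2. Extend $u$ to $\overline\Omega$ by taking its lower semicontinuous hull, and set $u=+\infty$ elsewhere. Its conjugate $w=u^*$ is finite on $\mathbb R^2$.

The set $\partial w(p)$ is the **contact set** of the supporting plane of slope $p$. A contact set containing an interior point of a ruling contains the whole ruling. Hence $\partial u$ is the same at all interior points of a ruling, and it lies on a line normal to the ruling.

We use Minty's parametrization. For a closed proper convex function $v$, every $z\in\mathbb R^2$ is uniquely
$$z=X(z)+P(z),\qquad P(z)\in\partial v(X(z)).$$
The maps $X,P$ are $1$-Lipschitz gradients of convex functions. At their differentiability points put
$$m=DP\operatorname{cof}DX=\operatorname{cof}DX-(\det DX)I,\qquad \omega=H(P):m .$$
The matrix $m$ is symmetric and $0\le m\le I$. Write $\omega^\pm$ for the positive and negative parts of $\omega$. Diagonalizing $DX$ gives two facts, in which $e,\nu$ are unit vectors.

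**(a)** If $\partial v^*(P(z))$ contains $X(z)+te$ for some $t>0$, then $DX\,e=e$. Hence
$$\omega(z)=\|DP\|\,H(P)e^\perp\cdot e^\perp .$$

**(b)** If $DX\,\nu=0$, then
$$\omega(z)=\|DX\|\,H(P)\nu\cdot\nu .$$
This applies if $\partial v(X(z))$ contains $P(z)+t\nu$ for some $t\ne0$. It also applies a.e. on any set where $X\cdot\nu$ is constant.

Convergence $u_k\to v$ of convex functions will mean epi-convergence. We use its standard properties (Rockafellar–Wets, *Variational Analysis*, 7.6, 7.17, 11.34, 12.35):

* A sequence with $u_k\ge0=u_k(0)$ has a convergent subsequence.
* Convergence is locally uniform in $\operatorname{int}\operatorname{dom}v$, and $\liminf u_k(y_k)\ge v(y)$ whenever $y_k\to y$.
* The conjugates converge, and the Minty maps converge locally uniformly. In particular, limits of subgradients are subgradients.

By weak continuity of Jacobians, $m_k\rightharpoonup m$ weak-* in $L^\infty$.

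For $v=u$, define
$$\mathcal L\psi=\operatorname{cof}H:D^2\psi=\operatorname{div}(\operatorname{cof}H\,\nabla\psi).$$
We have the following identities of measures, the first two on $\Omega$:
$$X_\#(m\,dz)=D^2u,\qquad X_\#(\omega\,dz)=\operatorname{div}\big(\nabla f(\nabla u)\big),\qquad P_\#(\omega\,dz)=\mathcal Lw. \tag{1}$$
For smooth functions these are the changes of variables $z=x+\nabla u(x)$ and $z=p+\nabla w(p)$. The general case follows by smooth convex approximation and the convergence properties above.

## 3. Two variational inequalities

A **chord** of an open convex set is a segment with its ends on the boundary and its interior in the set.

**Lemma 1.**

(I) *If $Z$ is compact and $Y=\bigcup_{z\in Z}\partial w(P(z))$ is contained in $\Omega$, then*
$$\int_Z\omega^+\le\int_{X^{-1}(Y)}\omega^- .$$

(II) *If $G\Subset\Omega$ is open and convex and no chord of $G$ is a ruling, then*
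$$\int_{X^{-1}(G)}\omega^+\le2\int_{X^{-1}(G)}\omega^- .$$

*Proof.* For any open $G\Subset\Omega$, let $u_t$ be the convex envelope of $u+t1_G$. Then $u\le u_t\le u+t1_G$. Every point of $G$ lies between two points of $\Omega\setminus G$, so $u_t\in\mathcal C$.

The function $\phi_t=(u_t-u)/t$ is Lipschitz and compactly supported in $\Omega$. By Carathéodory's formula for the envelope, compactness and lower semicontinuity, it increases as $t\downarrow0$ to
$$\phi(x)=\min\Big\{\sum\lambda_i1_G(x_i):\ x=\sum\lambda_ix_i,\quad u(x)=\sum\lambda_iu(x_i)\Big\}.$$
The minimum is over convex combinations of three points of $\overline\Omega$.

For $t<s$,
$$t\int|\nabla\phi_t|^2=\int\phi_t\,d(\Delta u-\Delta u_t)\le\int\phi\,d\Delta u-\int\phi_s\,d\Delta u_t .$$
Letting $t\to0$ and then $s\to0$ shows that the left side tends to zero. Taylor's formula and (1) give
$$0\le \frac{F(u_t)-F(u)}t\le-\int\phi_t(X)\,\omega+Ct\int|\nabla\phi_t|^2 .$$
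Since $0\le\phi\le1_G$, we obtain
$$\int\phi(X)\,\omega^+\le\int_{X^{-1}(G)}\omega^- . \tag{2}$$

In the formula for $\phi(X(z))$, all points with positive weight belong to $\partial w(P(z))$. Thus $\phi(X(z))=1$ if this contact set lies in $G$. Letting $G$ decrease to the compact set $Y$ proves (I).

For (II), split the $z$-plane according to the dimension of $\partial w(P(z))$. In dimension zero, $\phi(X)=1_G(X)$. Dimension two occurs for only countably many slopes, and there $DP=0$ and $\omega=0$ a.e.

The slopes with one-dimensional contact sets form a countably rectifiable set $\Sigma$. Let $\nu_p$ be the unit normal of $\partial w(p)$. Since $P^{-1}(p)=p+\partial w(p)$, fact (a) and the coarea formula (Federer, *Geometric Measure Theory*, 3.2.22) give, for Borel $g\ge0$,
$$\int_{P^{-1}(\Sigma)}g(X)\,\omega^+=\int_\Sigma\big(H(p)\nu_p\cdot\nu_p\big)_+\int_{\partial w(p)}g\,d\mathcal H^1\,d\mathcal H^1(p).$$
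By hypothesis, a contact segment that meets $G$ has an end in $G$. On its intersection with $G$, the function $\phi$ either equals $1$ or decreases linearly from $1$ to $0$. Its mean there is at least $1/2$. Hence the left side of (2) is at least $\frac12\int_{X^{-1}(G)}\omega^+$. ∎

**Lemma 2.** *Let $\psi$ be smooth and convex on $\mathbb R^2$, with $\{\psi>w\}$ bounded and $\psi(0)\le w(0)$. Then*
$$\int(\psi-w)_+\,d\mathcal Lw+\int(\psi-w)_+\,\mathcal L\psi\,dp\ge0 .$$

*Proof.* Put $\tilde w=\max(w,\psi)$, $\phi=\tilde w-w$ and $\tilde u=\tilde w^*$. Then $u-\max\phi\le\tilde u\le u$, and $\inf\tilde u=-\tilde w(0)=-w(0)\ge0$. So $\tilde u\in\mathcal C$.

The Monge–Ampère measure $\mu_w$ is the image of Lebesgue measure on $\Omega$ under $\nabla u$. Thus $F(u)=\int f\,d\mu_w$, and likewise for $\tilde u$. For smooth functions of two variables,
$$2(\det D^2\tilde w-\det D^2w)=\operatorname{cof}D^2(w+\tilde w):D^2\phi .$$
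Apply this to mollifications, multiply by $f$, and integrate by parts twice. Cofactors of Hessians are divergence free, so in the limit
$$0\le2\big(F(\tilde u)-F(u)\big)=\int\phi\,d(\mathcal Lw+\mathcal L\tilde w).$$
Finally, $\nabla\tilde w=\nabla\psi$ a.e. where $\nabla\phi\ne0$. The divergence form of $\mathcal L$ therefore gives $\int\phi\,d\mathcal L\tilde w=\int\phi\,\mathcal L\psi$. ∎

One consequence is that
$$H(\nabla u(x))\text{ has a positive eigenvalue for every }x\in\Omega_*. \tag{3}$$
Indeed, take $\psi(p)=x\cdot p-u(x)+h$. As $h\downarrow0$, the support of $\phi=(\psi-w)_+$ shrinks to $\nabla u(x)\ne0$. Lemma 2 then reads $\int\operatorname{cof}H\,\nabla\phi\cdot\nabla\phi\ge0$, so $H(\nabla u(x))$ is not negative definite.

## 4. Propagation of rulings

Call $y\in\Omega$ **good** if it is interior to a ruling whose normal satisfies $H(p)\nu\cdot\nu>0$ for all $p\in\partial u(y)$.

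**Lemma 3.** *Let a diameter of a disc $B(x_0,r)\Subset\Omega$ be a ruling, with unit normal $\nu$. Suppose that*
$$H(p)\nu\cdot\nu\ge\lambda>0,\qquad\|H(p)\|\le\Lambda\qquad\text{for all }p\in\partial u(B(x_0,r)).$$
*Put $\kappa=\lambda/(4\Lambda)$. Then every point of the open rhombus with vertices $x_0\pm r\nu^\perp$ and $x_0\pm\kappa r\nu$ is good.*

*Proof.* Choose coordinates with $x_0=0$, $r=1$ and $\nu=e_1$. For the slopes in question,
$$H(p)\xi\cdot\xi\ge\tfrac\lambda2(\xi_1^2-C_0\xi_2^2),\qquad C_0=6\Lambda^2/\lambda^2,\qquad 2C_0\kappa^2<1. \tag{4}$$
Interior points of the given diameter are good. By symmetry, it remains to treat a point $x$ of the open triangle with vertices $(0,\pm1)$ and $c=(\kappa,0)$.

Parametrize the two sides through $c$ by $a(s)=(\kappa s,s-1)$ and $b(t)=(\kappa t,1-t)$, with $s,t\in[0,1]$. Let $\mathcal S$ be the compact set of pairs $(s,t)$ for which $u$ is affine on $[a(s),b(t)]$. It contains $(0,0)$ and $(1,1)$. Each nondegenerate such segment has direction $(d,1)$ with $|d|\le\kappa$. By (4), it suffices to show that $x$ lies on one of them. Suppose it does not.

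*Step 1: a polygon none of whose chords is a ruling.* Split $\mathcal S$ into $\mathcal S_0$ and $\mathcal S_1$, according as $x$ does or does not belong to $\operatorname{conv}\{a(s),b(t),c\}$. Both parts are compact, since $x$ is never on the boundary of such a triangle.

Choose $(s_0,t_0)\in\mathcal S_0$ maximizing $s+t$. Then choose $(s_1,t_1)\in\mathcal S_1$ minimizing $s+t$ subject to $s\ge s_0$ and $t\ge t_0$. The box $[s_0,s_1]\times[t_0,t_1]$ contains no other member of $\mathcal S$. Put
$$I_i=[a(s_i),b(t_i)],\qquad G=\operatorname{int}\operatorname{conv}(I_0\cup I_1).$$
Then $x\in G$.

Suppose a chord of $G$ is a ruling, and let $\Phi$ be a contact set containing it. If an end of the chord is interior to $I_i$, then $\Phi\supset I_i$. Consequently both ends lie in the convex hull of $\Phi\cap a([s_0,s_1])$ and $\Phi\cap b([t_0,t_1])$. The midpoint of the chord, which is in $G$, therefore lies on a segment $[a(s),b(t)]\subset\Phi$ with $(s,t)$ in the box. This is a third member of $\mathcal S$ in the box, a contradiction.

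Lemma 1(II) now gives $\int_{X^{-1}(G)}\omega\le\int_{X^{-1}(G)}\omega^-$. By (4),
$$\omega\ge\tfrac\lambda2(m_{11}-C_0m_{22}),\qquad \omega^-\le\tfrac\lambda2C_0m_{22}.$$
Using (1), we obtain for the second derivative measures
$$u_{11}(G)\le2C_0\,u_{22}(G). \tag{5}$$

*Step 2: the opposite inequality.* Subtract a supporting affine function so that $u\ge0$, $u=0$ on $I_0$, and the one-sided derivative in direction $e_1$ vanishes in the interior of $I_0$. This does not change $D^2u$.

For $y\in G$, the vectors $y-a(s_0)$ and $y-b(t_0)$ are positive multiples of $(d,1)$ and $(d',-1)$, where $|d|,|d'|\le\kappa$ and $d+d'>0$. By convexity, $\nabla u(y)$ has nonnegative scalar product with both. Thus $|u_2|\le\kappa u_1$ a.e. in $G$.

The inner trace of $\nabla u$ on $I_0$ is zero. On the rest of $\partial G$ the outer normal satisfies $|n_2|\le\kappa n_1$. The Gauss–Green formula for $\nabla u\in BV(G)$ gives
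$$u_{22}(G)=\int_{\partial G}u_2n_2\le\kappa^2\int_{\partial G}u_1n_1=\kappa^2u_{11}(G).$$
Together with (5) and $2C_0\kappa^2<1$, this forces $D^2u=0$ in $G$. Then every chord of $G$ is a ruling, contradicting Step 1. ∎

**Lemma 4.** *The function $u$ is differentiable at every good point.*

*Proof.* We may assume that $u$ is nonconstant, so $u<M$ in $\Omega$. Suppose $u$ is not differentiable at a good point. Choose coordinates with its ruling on $\{x_1=0\}$. The subdifferential there is $[p-de_1,p+de_1]$ with $d>0$, and $f$ is strictly convex on this interval.

Let $\ell$ be the supporting affine function of slope $p$. Then $u\ge\ell+d|x_1|$, and the contact set is a segment $\{0\}\times J$. For $0<t<1$, the function
$$u_t=\max\big(u,\ \ell+t(M-\ell)\big)$$
belongs to $\mathcal C$, and differs from $u$ only where $|x_1|\le Ct$.

Substitute $x_1=ts$. If $x_2\notin J$, then $u_t=u$ for small $t$, by lower semicontinuity. If $x_2$ is interior to $J$ and $s\ne0$, then $(u-\ell)/t\to d|s|$, and the subgradients of $u$ tend to $p+d\operatorname{sgn}(s)e_1$. Since $f$ is bounded, dominated convergence gives
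$$\frac{F(u_t)-F(u)}t\to\big(2f(p)-f(p-de_1)-f(p+de_1)\big)\int_J\frac{M-\ell(0,x_2)}d\,dx_2<0 .$$
This contradicts minimality. ∎

## 5. Blow-ups cannot be supersolutions

Let $u$ be differentiable at $x_k$, with tangent affine function $\ell_k$ of slope $p_k$. Given invertible matrices $T_k$ and numbers $h_k,c_k>0$, define
$$u_k(y)=\frac{(u-\ell_k)(x_k+T_ky)}{h_k},\qquad w_k=u_k^*,\qquad A_k=h_kT_k^{-T},$$
$$f_k(\xi)=c_k^{-1}f(p_k+A_k\xi),\qquad H_k=D^2f_k .$$
Both $u_k$ and $w_k$ are nonnegative and vanish at $0$. Let $X_k,P_k,\omega_k,\mathcal L_k$ be the objects of Section 2 for the pair $(u_k,f_k)$.

The rescaled functional is a positive multiple of $F$. Hence Lemmas 1–3 hold for $(u_k,f_k)$, with the same proofs. The only change is that the condition at $0$ in Lemma 2 is now imposed at $-A_k^{-1}p_k$. Good points correspond to good points.

If $u_k\to v$ and $H_k\to H_\infty$ locally uniformly, then $\omega_k\rightharpoonup\omega_\infty$ weak-* in $L^\infty_{\rm loc}$. Here $X_\infty,P_\infty,\omega_\infty$ are associated with $(v,H_\infty)$.

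**Lemma 5.** *Assume these convergences, and that $A_k\to0$ and $\inf|p_k|>0$. Assume also that, for some $R$:*

(i) *$|\xi|+|y|\le R$ whenever $w_k(\xi)\le\frac12$ and $y\in\partial w_k(\xi)$;*

(ii) *either some vector $e$ satisfies $\operatorname{cof}H_\infty\,e\cdot e<0$ on $\overline B_R$, or $H_\infty$ is a nonzero constant matrix.*

*Then $\omega_\infty>0$ on a set of positive measure.*

*Proof.* Suppose $\omega_\infty\le0$ a.e. By (i) and convexity, $w_k\le\frac18$ on $B_{1/(8R)}$, and $w_k(\xi)\ge|\xi|/(2R)$ for $|\xi|\ge R$. For a vector $e$, take $\eta\ge0$ so small that
$$\psi(\xi):=\tfrac14+\eta\sqrt{1+(e\cdot\xi)^2}<\max\Big(\frac12,\frac{|\xi|}{2R}\Big)\qquad\text{for all }\xi.$$
Then $\phi_k=(\psi-w_k)_+$ vanishes outside $\{w_k<\frac12\}$, and $\phi_k\ge\frac18$ on $B_{1/(8R)}$.

The function $w_k(P_k)+|X_k|^2/2$ is the Moreau envelope of $w_k$. It has gradient $X_k$ and vanishes at $0$, so it converges locally uniformly. Hence the nonnegative functions $\phi_k(P_k)$, which are supported in $\overline B_R$, converge uniformly. By (1),
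$$\lim\int\phi_k\,d\mathcal L_kw_k=\lim\int\phi_k(P_k)\,\omega_k\le0. \tag{6}$$

If the first alternative in (ii) holds, use that vector $e$ and $\eta>0$. Then $\int\phi_k\mathcal L_k\psi\le-c<0$ for large $k$. Since $|A_k^{-1}p_k|\to\infty$, Lemma 2 applies and contradicts (6).

Otherwise $H_\infty$ is constant, nonzero and positive semidefinite. Take $\eta=0$, and let $e$ be a unit eigenvector of $\operatorname{cof}H_\infty$ with positive eigenvalue. Since $|\nabla\phi_k|\le R$,
$$\int\phi_k\,d\mathcal L_kw_k=\int\operatorname{cof}H_k\nabla\phi_k\cdot\nabla\phi_k\ge c\int|\partial_e\phi_k|^2-o(1).$$
The last integral is bounded away from zero by the one-dimensional Poincaré inequality. This again contradicts (6). ∎

## 6. Choosing the blow-up

For $x\in\Omega$ and $h>0$, consider the symmetric convex body
$$K_h(x)=\{y:\ u(x+y)+u(x-y)-2u(x)\le h\}.$$
Given $x_k$ and $h_k$, John's theorem provides $T_k=O_k\operatorname{diag}(\varepsilon_k,r_k)$, with $O_k$ orthogonal and $0<\varepsilon_k\le r_k$, such that
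$$T_k\overline B_1\subset K_{h_k}(x_k)\subset T_k\overline B_{\sqrt2}. \tag{7}$$
With this normalization, $0\le u_k(y)\le|y|$ on $\overline B_1$.

The bodies $K_h(x)$ can be arbitrarily eccentric, so the Lebesgue density theorem does not apply to them. The next lemma replaces it.

**Lemma 6.** *Let $E\subset\Omega$ be a compact set of differentiability points with $|E|>0$, and put $\widehat E=\bigcup_{x\in E}\partial w(\nabla u(x))$. There are $x_k\in E$ and $h_k\to0$ such that, with the normalization (7):*

* *$u_k$ converges to some $v$;*
* *condition (i) of Lemma 5 holds;*
* *every nonempty open subset of $D=\operatorname{int}\operatorname{dom}v$ meets $T_k^{-1}(\widehat E-x_k)$ for all large $k$.*

*Proof. Step 1: condition (i).* Put
$$\Gamma(x,p)=u(x)+w(p)-x\cdot p\ge0,\qquad S_h(p)=\{\Gamma(\cdot,p)\le h\}.$$
These sets are convex bodies in $\overline\Omega$, and $|S_{th}(p)|\le t^2|S_h(p)|$ for $t\ge1$.

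For a planar convex body $S$ with centroid $c$, write $t*S=c+t(S-c)$. Recall that $-\frac12(S-c)\subset S-c$. It follows that an affine function $g\ge0$ on $S$ satisfies $\max_Sg\le6\min_{\frac12*S}g$.

Fix $h$, and choose a maximal family of slopes $q_i$ for which the sets $\frac12*S_h(q_i)$ are disjoint. Put $S^i=S_{12h}(q_i)$. Then $\sum|S^i|\le576|\Omega|$.

For any $p$, the set $\frac12*S_h(p)$ meets some $S_h(q_i)$. The affine function $g=\Gamma(\cdot,q_i)-\Gamma(\cdot,p)+h$ is nonnegative on $S_h(p)$, and is at most $2h$ at a common point. Hence $\Gamma(\cdot,q_i)\le g\le12h$ on $S_h(p)$. Thus $S_h(p)\subset S^i$.

Choose $\theta>0$, independent of $h$, so small that
$$E_h=E\setminus\bigcup_i\big(S^i\setminus(1-\theta)*S^i\big)$$
has measure at least $|E|/2$.

Let $x\in E_h\cap S_h(p)$, take $i$ as above, and let $c$ be the centroid of $S^i$. For $y\in\frac\theta2(S^i-c)$, both $x+y$ and $x-y$ lie in $S^i$. So $y/24\in K_h(x)$, and
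$$|S_h(p)|\le|S^i|\le(48/\theta)^2|K_h(x)|. \tag{8}$$

Now let $x_k\in E_{h_k}$ and $w_k(\xi)\le\frac12$. Since $w_k(\xi)\ge|\xi|-1$, we have $|\xi|\le\frac32$. The convex set
$$\{y:\ u_k(y)+w_k(\xi)-y\cdot\xi\le1\}$$
contains $B_{1/5}$ and $\partial w_k(\xi)$. By (7) and (8), its area is uniformly bounded, and hence so is its diameter. This proves (i) for any choice of $x_k\in E_{h_k}$.

*Step 2: density.* The set $\widehat E$ is compact. Choose an open set $N_k\supset\widehat E$ with $|N_k\setminus\widehat E|\le k^{-4}$. By compactness and lower semicontinuity, there is $h_k\le1/k$ such that $S_{kh_k}(\nabla u(x))\subset N_k$ for all $x\in E$. Write $K=K_{h_k}$ and
$$V(x)=\big\{x'\in(\Omega\cap N_k)\setminus\widehat E:\ x-x'\in kK(x'),\ \ |K(x')|\le k|K(x)|\big\}.$$
Fubini's theorem gives
$$\int_E\frac{|V(x)|}{|K(x)|}\,dx\le k^3|N_k\setminus\widehat E|\le\frac1k .$$
Choose $x_k\in E_{h_k}$ with $|V(x_k)|/|K(x_k)|\to0$, and pass to a subsequence with $u_k\to v$.

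Let $B\Subset D$ be a disc, $y\in B$ and $x'=x_k+T_ky$. The functions $u_k$ are uniformly bounded near $\overline B$ for large $k$. Hence $x'\in\Omega\cap N_k$, and $T_k^{-1}K(x')$ contains a fixed disc about $0$.

The sets $T_k^{-1}K(x')$ are also uniformly bounded. Indeed, if $\zeta$ belongs to one of them, then $u_k(y\pm\zeta)\le C$. For a small fixed $t>0$, convexity gives
$$u_k(\pm t\zeta)\le tC+(1-t)\,u_k\Big(\frac{-ty}{1-t}\Big)\le t(C+|y|)\le\tfrac12 .$$
So $|t\zeta|\le\sqrt2$ by (7).

Consequently, for large $k$, every such $x'$ lies in $\widehat E\cup V(x_k)$. The rescaled area of $V(x_k)$ tends to zero, which proves the last assertion. ∎

## 7. Almost every tangent plane contains a suitable ruling

Call $x\in\Omega_*$ **bad** if, for $p=\nabla u(x)$, the contact set $\partial w(p)$ contains no segment whose normal satisfies $H(p)\nu\cdot\nu>0$. Bad points form a Borel set. By (3), the contact set of a bad point is a point or a segment. It contains no good point.

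**Proposition 7.** *The set of bad points has measure zero.*

*Proof.* By Alexandrov's theorem, it suffices to consider bad points at which $u$ has a second order expansion. They fall into three classes:

* **A:** $x$ is not interior to any ruling;
* **B:** $D^2u(x)=0$;
* **C:** $x$ is interior to a ruling and $D^2u(x)\ne0$.

For each class, we assume it has positive measure and construct a blow-up contradicting Lemma 5.

### Classes A and B

In class A, $\operatorname{diam}K_h(x)\to0$ as $h\to0$. In class B, $|K_h(x)|\to0$, since the contact set has zero area. By Egorov's theorem, choose a compact subset $E$ of the class, of positive measure, on which the relevant convergence is uniform. We may also require that, uniformly on $E$,
$$u(x+y)-u(x)-\nabla u(x)\cdot y=\begin{cases}O(|y|^2)&\text{in class A},\\ o(|y|^2)&\text{in class B}.\end{cases}$$
Apply Lemma 6. In both classes $\varepsilon_k\to0$ and $r_k$ is bounded. In class A, also $r_k\to0$. Thus, for each fixed $C$,
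$$\sup_{|y|\le C\varepsilon_k}(u-\ell_k)(x_k+y)=o(\varepsilon_k^2/r_k). \tag{9}$$
Since $2T_ke_1\notin K_{h_k}(x_k)$, it follows that
$$\rho_k:=\frac{\varepsilon_k^2}{r_kh_k}\to\infty,\qquad \|A_k\|=\frac{h_k}{\varepsilon_k}\to0 .$$

*Step 1: the coefficients become constant.* Take $c_k=\|A_k^TH(p_k)A_k\|$. On $E$, both $|\nabla u|$ and $|\det H(\nabla u)|$ are bounded away from zero. Taking determinants gives $c_k\ge c\,h_k^2/(\varepsilon_kr_k)$. Since $f\in C^3$,
$$\|H_k(\xi)-H_k(0)\|\le C|\xi|/\rho_k\qquad\text{for }|\xi|\le\rho_k. \tag{10}$$
Along a subsequence, $H_k$ converges locally uniformly to a constant matrix $H_\infty$ of norm one. All hypotheses of Lemma 5 now hold.

We also need to control $H_k$ at large subgradients of $u_k$. Pass to a subsequence on which $r_k/\varepsilon_k$ is bounded or tends to infinity. Put $W=\mathbb R^2$ in the first case and $W=D+\mathbb Re_1$ in the second.

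In both cases $u_k/\rho_k\to0$ on $W$. In the first case this is (9). In the second, it holds on $D$, and on the first coordinate axis by (9). Every point of $W$ is a convex combination of points of these two sets.

By convexity, the subgradients of $u_k$ are $o(\rho_k)$ locally uniformly in $W$. So (10) gives
$$\sup_{\xi\in\partial u_k(W')}\|H_k(\xi)-H_\infty\|\to0\qquad\text{for every compact }W'\subset W. \tag{11}$$
Each such $W'$ lies in the interior of $\operatorname{dom}u_k$ for large $k$.

Furthermore, $\omega_\infty=0$ a.e. on $\{X_\infty\notin W\}$. This set can be nonempty only in the second case. There $X_\infty\in\partial W$, so $X_\infty\cdot e_2$ takes at most two values. Also $|H_k(0)_{22}|\le C\varepsilon_k/r_k\to0$. The claim follows from (b).

Lemma 5 therefore provides a compact set $Z$ of positive measure, consisting of differentiability points of $X_\infty$, such that
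$$\omega_\infty>0\ \text{ on }Z,\qquad X_\infty(Z)\subset W .$$
We will show that $\int_Z\omega_\infty\le0$.

*Step 2: long rulings contribute no positive mass.* Fix a small $\delta>0$. Consider the differentiability points $z\in Z$ of $X_k$ for which
$$\partial w_k(P_k(z))\not\subset B(X_k(z),\delta).$$
We claim that $\omega_k^+\to0$ uniformly on these points.

Otherwise, (a) gives a subsequence of rulings of length $\delta$, starting at $X_k(z_k)$ and lying in $\partial w_k(P_k(z_k))$, whose unit normals satisfy $H_\infty\nu_k\cdot\nu_k\ge c>0$. By (11) and Lemma 3, discs of a fixed radius about their midpoints consist of good points.

On these rulings $u_k(y)\le y\cdot P_k(z_k)$ is bounded. So the midpoints subconverge to a point of $\operatorname{dom}v\subset\overline D$. Along a subsequence, the discs then contain a fixed nonempty open subset of $D$. This contradicts Lemma 6, because $\widehat E$ contains no good point.

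By a diagonal argument, there are $\delta_k\to0$ such that the sets
$$Z_k=\{z\in Z:\ \partial w_k(P_k(z))\subset B(X_k(z),\delta_k)\}$$
satisfy
$$\int_{Z\setminus Z_k}\omega_k^+\to0. \tag{12}$$

*Step 3: the remaining positive mass is cancelled nearby.* Consider pairs $z,z'$ such that
$$z\in Z_k,\qquad X_k(z')\in\partial w_k(P_k(z)),\qquad\omega_k(z')<0 .$$
We claim that $|z-z'|\to0$ uniformly over these pairs.

We already know that $|X_k(z')-X_k(z)|<\delta_k$. If the claim fails, there is a subsequence of pairs with $z_k\to z\in Z$ and
$$P_k(z_k')-P_k(z_k)=t_k\nu_k,\qquad t_k\ge t>0,\qquad|\nu_k|=1,\qquad \nu_k\to\nu .$$
Both slopes belong to $\partial u_k(X_k(z'_k))$. Fact (b) gives $H_k(P_k(z'_k))\nu_k\cdot\nu_k<0$, so $H_\infty\nu\cdot\nu\le0$ by (11). Passing to the limit in the subgradients gives
$$P_\infty(z)+t\nu\in\partial v(X_\infty(z)).$$
By (b) again, $\omega_\infty(z)\le0$. This contradicts $z\in Z$ and proves the claim.

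Apply Lemma 1(I) to compact subsets of $Z_k$. By the claim, there are $\eta_k\to0$ such that
$$\int_{Z_k}\omega_k^+\le\int_{\{\operatorname{dist}(\cdot,Z)\le\eta_k\}}\omega_k^-=\int_Z\omega_k^-+o(1).$$
The last equality holds because $Z$ is compact and the $\omega_k$ are locally uniformly bounded. With (12), this gives $\int_Z\omega_k\le o(1)$. Hence $\int_Z\omega_\infty\le0$, a contradiction. Classes A and B are null.

### Class C

Let $x_0$ be any point of class C, and put $p_0=\nabla u(x_0)$. Rotate coordinates so that its contact set is $x_0+\{0\}\times\overline J$, where $J$ is a bounded open interval containing $0$. Then $D^2u(x_0)=\operatorname{diag}(\gamma,0)$ with $\gamma>0$, and $H_{11}(p_0)\le0$.

Rescale at $x_k=x_0$, with $\varepsilon_k\to0$ and
$$T_k=\operatorname{diag}(\varepsilon_k,1),\qquad h_k=\varepsilon_k^2,\qquad A_k=\operatorname{diag}(\varepsilon_k,\varepsilon_k^2).$$
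Pass to a limit $v$. We have $u_k=0$ on $\{0\}\times\overline J$, and $u_k(s,0)\to\gamma s^2/2$. So $v$ is finite on the strip $W=\mathbb R\times J$, and $v(s,0)=\gamma s^2/2$. Lower semicontinuity of $u$ gives $v=+\infty$ outside $\overline W$.

For a small fixed $\theta>0$ and any $y\in\overline W$, we can write $(\theta y_1,0)=\theta y+(1-\theta)(0,t)$ with $t\in J$. Therefore $v(y)\ge\gamma\theta y_1^2/2$, and $v^*$ is finite everywhere. It is coercive because $0\in W$. Thus $w_k\to v^*$ locally uniformly, and condition (i) of Lemma 5 holds for large $k$.

If $H_{11}(p_0)<0$, take $c_k=\varepsilon_k^2$. Then $H_\infty=\operatorname{diag}(H_{11}(p_0),0)$ and $\omega_\infty\le0$, contradicting Lemma 5. Hence, at every point of class C, the normal of the contact segment satisfies
$$H(\nabla u)\nu\cdot\nu=0. \tag{13}$$

Suppose class C has positive measure. By Lusin's theorem, the contact segment depends continuously on the point on some compact subset $E$ of positive measure. Let $x_0\in E$ be a density point. Perform the same blow-up, now with $c_k=\varepsilon_k^3$. Locally uniformly,
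$$H_k(\xi)\to H_\infty(\xi)=\begin{pmatrix}\alpha\xi_1&\beta\\ \beta&0\end{pmatrix},\qquad\alpha=f_{111}(p_0),\quad\beta=f_{12}(p_0)\ne0 .$$
Condition (ii) of Lemma 5 holds with $e=(1,\eta\beta)$, for $\eta>0$ small.

Fix $s\in\mathbb R$. By density, $E$ contains points $x_0+\varepsilon_k(s,0)+o(\varepsilon_k)$. Their rescalings tend to $(s,0)$. Along a subsequence, the gradients of $u_k$ at these points tend to some $\xi\in\partial v(s,0)$, so $\xi_1=\gamma s$.

Their rescaled contact segments stay bounded, since $v^*$ is finite. They subconverge to a ruling $I_s$ of $v$ through $(s,0)$, whose projection on the second axis is $\overline J$. If its direction is $(d,1)$, then (13) passes to the limit as $\alpha\gamma s-2\beta d=0$. Thus
$$I_s=\{(s(1+\mu t),t):\ t\in\overline J\},\qquad\mu=\frac{\alpha\gamma}{2\beta}.$$

At $(s,0)$, the convex function $v$ has two-sided derivatives along $e_1$ and along $I_s$. It is therefore differentiable there, and hence on the whole interior of $I_s$, with gradient $\xi$. Different values of $s$ give different gradients, so these interiors are disjoint. It follows that $1+\mu t\ne0$ on $J$, and the interiors fill $W$.

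By (a) and the limiting form of (13), $\omega_\infty=0$ a.e. on $\{X_\infty\in W\}$. By (b) and $(H_\infty)_{22}=0$, the same holds on $\{X_\infty\in\partial W\}$. So $\omega_\infty=0$ a.e., contradicting Lemma 5. ∎

## 8. Proof of the theorems

*Proof of Theorem 2.* Let $\mathcal G$ be the interior of the set of good points. By Lemma 4, $u$ is differentiable throughout $\mathcal G$. Being convex, it is $C^1$ there. It remains to show that $|\Omega_*\setminus\mathcal G|=0$.

Discard from $\Omega_*$ the bad points and the boundaries of the countably many two-dimensional contact sets. By Proposition 7, this removes a null set.

Every remaining point $x$ is an endpoint of a ruling with $H(\nabla u(x))\nu\cdot\nu>0$. Subgradients near $x$ are close to $\nabla u(x)$, so Lemma 3 applies to a sufficiently short such ruling. Hence $\mathcal G$ contains an open rhombus with a vertex at $x$. In particular, $x$ is not a density point of $\Omega\setminus\mathcal G$. The Lebesgue density theorem gives $|\Omega_*\setminus\mathcal G|=0$. ∎

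*Proof of Theorem 1.* For Newton's integrand and a unit vector $\nu$,
$$H(p)\nu\cdot\nu=\frac{8(p\cdot\nu)^2-2(1+|p|^2)}{(1+|p|^2)^3}.$$
So $\det H(p)<0$ for $|p|\ge1$. By the theorem of Buttazzo, Ferone and Kawohl quoted in Section 1, almost every point of $\Omega$ either lies in $\Omega_*$ or has $\nabla u=0$.

Points with $\nabla u=0$ belong to the convex set $\{u=\min u\}$, whose boundary is null. Therefore
$$\mathcal R=\mathcal G\cup\operatorname{int}\{u=\min u\}$$
is open and has full measure. Properties 1 and 2 hold on both parts. Property 3 is the inequality $H(p)\nu\cdot\nu>0$ at good points. ∎
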